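\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Jdim}{Jdim}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\PP}{\mathbb{P}^{1}}
\newcommand{\Adef}{A_{\mathrm{def}}}
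\newcommand{\Acon}{A_{\mathrm{con}}}
\newcommand{\Wini}{W_{\mathrm{ini}}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Contractibility and the realisation of Jacobi algebras]
{Contractibility of rational curves and the realisation of Jacobi algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Contraction algebras were attached to threefold flops by Donovan--Wemyss (2016).
For a single curve in a smooth threefold, they are Jacobi algebras of potentials
in noncommuting variables, and they grow at most linearly. The Realisation
Conjecture of Brown--Wemyss asserts that every Jacobi algebra of at most linear
growth is the contraction algebra of a flop or of a crepant divisorial
contraction. They treated types $A$ and $D$, leaving type $E$ open.

In this paper, we prove the Realisation Conjecture. In the language of Wu's description of
a Calabi--Yau algebra as the quotient of a larger algebra by a frozen idempotent,
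we construct the missing frozen vertex as the structure sheaf of a formal
threefold. For this, we establish a contractibility criterion. It shows that a
connected union of smooth rational curves in any complex variety can be
contracted to a point, with vanishing higher direct images of the structure
sheaf, if and only if its noncommutative deformation algebra is
finite-dimensional.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a smooth surface, the intersection form decides whether a curve can be
contracted. In dimension three, numerical data no longer suffice. Let
$C\cong\PP$ be a curve in a smooth threefold $X$ with $K_X\cdot C=0$.
Reid~\cite{Re} showed that a curve with normal bundle $\co\oplus\co(-2)$ contracts
exactly when it does not move. For the normal bundle $\co(1)\oplus\co(-3)$, this
test fails and one has to study the higher order neighbourhoods of $C$, see
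\cite[Lecture 16]{CKM} and \cite{Ji}.

Donovan and Wemyss~\cite{DW1,DW2} considered the algebra $\Adef$ of
noncommutative deformations of $\co_C(-1)$. Suppose that $C$ is already known to
be a fibre of a birational morphism $f$ with $\mathbf{R}f_*\co=\co$. They
identified $\Adef$ with the \emph{contraction algebra} of $f$ and proved that it
is finite-dimensional if and only if $f$ contracts nothing else near $C$. Without
a given morphism, the problem of whether a curve with finite-dimensional $\Adef$
contracts remained open. It was studied by Hua--Keller~\cite{HK}, who call such
curves nc rigid, and by Brown--Wemyss~\cite{BW1,BW2}.

For a crepant contraction of one curve in a smooth threefold, the contraction
algebra is the Jacobi algebra $\Jac(W)$ of a potential $W$ in noncommuting
variables. Its growth exponent $\Jdim$ is at most $1$. The \emph{Realisation
Conjecture} of Brown and Wemyss~\cite{BW1} is the converse: every potential with
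$\Jdim\Jac(W)\leqslant1$ comes from geometry. Their normal forms in types $A$ and
$D$ reduce it to the potentials $x^3+(\text{higher terms})$ in two variables.
These should account for the flops of lengths $3$, $4$, $5$ and $6$ in the
classification of Katz--Morrison~\cite{KM}. To our knowledge, this case was open.

The aim of this paper is to solve both problems.

\begin{Thm}[Theorem~\ref{Thm:main}]
Let $W$ be a potential in $\mathbb{C}\langle\!\langle x_1,\dots,x_r\rangle\!\rangle$
with no terms of length less than $2$. The following statements are equivalent.
\begin{itemize}
\item[a)] $\Jdim\Jac(W)\leqslant1$.
\item[b)] $\Jdim\Jac(W)<3$.
\item[c)] $\Jac(W)$ is the contraction algebra of a crepant resolution
$Y\to\Spec R$ of a complete local Gorenstein threefold whose reduced closed fibre
is $\PP$.
\end{itemize}
The finite-dimensional algebras $\Jac(W)$ are exactly the contraction algebras of
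smooth irreducible threefold flops.
\end{Thm}

\begin{Thm}[Theorem~\ref{Thm:isolated} and Corollary~\ref{Cor:Artin}]
Let $X$ be a complex variety, of any dimension and with any singularities. Let
$C\subseteq X$ be a connected union of smooth rational curves. Then $\Adef$ is
finite-dimensional if and only if there is a proper morphism $g\colon X\to X'$ to
an algebraic space which contracts $C$ to a point, is an isomorphism elsewhere,
and satisfies $\mathbf{R}g_*\co_X=\co_{X'}$.
\end{Thm}

We borrow the language of frozen vertices from Wu's work on Higgs categories~\cite{Wu}. There, a
Calabi--Yau dg algebra $\overline{A}$ is studied as the quotient of a larger
algebra $A$ by a frozen idempotent $e$. The modules over $\overline{A}$ are the
$A$-modules which vanish at the frozen vertex. When $A$ is concentrated in degree
$0$, the cluster category of $\overline{A}$ is the singularity category of the
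boundary algebra $eAe$. In Wu's setting $A$ is given and $H^0(A)$ is
finite-dimensional, so his theorems do not apply here. Our setting resembles his picture read in the
opposite direction, starting from the quotient:
\[
\begin{array}{l|l}
\text{frozen vertex}&\text{the structure sheaf of a formal neighbourhood $\fX$ of $C$}\\
\text{modules vanishing there}&\text{sheaves $E$ with $\mathbf{R}\Gamma(E)=0$}\\
\text{boundary algebra}&R=H^0(\fX,\co_\fX).
\end{array}
\]
The main point is that the middle row controls the last one. A finiteness
condition on sheaves without cohomology forces $R$ to have enough elements to
contract $C$ (Theorem~\ref{Thm:criterion}). It remains to attach a frozen vertex
to a given Jacobi algebra. For potentials made of symmetrised monomials, which we
call necklace potentials, a suitable $\fX$ is known from the work of
Ferrari~\cite{Fe}, Aspinwall--Katz~\cite{AK} and Brown--Wemyss~\cite{BW2}. We show
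that every potential in two variables of less than cubic growth can be brought
into this form. We never need to compute a Jacobi algebra of type $E$.

The paper is organised as follows. Section~\ref{Sec:prelim} recalls Jacobi
algebras, deformation algebras and contraction algebras. In
Section~\ref{Sec:contract}, we prove the contractibility criteria. In
Section~\ref{Sec:growth}, we exhibit families of potentials of at least cubic
growth. Section~\ref{Sec:normal} divides the remaining potentials into seven types
and transforms them into necklace potentials. In the last section, we check our
criterion for each type, deduce the Realisation Conjecture and apply it to cluster
categories.

\section*{Notation and conventions}
We work over $k=\mathbb{C}$. Algebras of power series carry the adic topology, and
their ideals are closed. Finite-dimensional modules over them are nilpotent. In
Section~\ref{Sec:real}, we use left modules. The \emph{Loewy length} of an object of
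finite length is the least length of a filtration with semisimple factors.

\section{Preliminaries}\label{Sec:prelim}

\subsection{Jacobi algebras}
A \emph{potential} in $x_1,\dots,x_r$ is a possibly infinite linear combination $W$
of cyclic words of length at least $2$. Its \emph{Jacobi algebra} is
\[
\Jac(W)=k\langle\!\langle x_1,\dots,x_r\rangle\!\rangle/(\partial_{x_1}W,\dots,\partial_{x_r}W),
\]
where $\partial_{x_i}$ is the cyclic derivative. We have
$\sum_i[x_i,\partial_{x_i}W]=0$. The algebra $\Jac(Q,W)$ of a quiver with potential
is defined in the same way. Two potentials are \emph{equivalent} if an automorphism
takes one to the other. By the chain rule~\cite{DWZ}, their Jacobi algebras are
then isomorphic. Following~\cite{BW1}, we put
\[
\Jdim J=\inf\{s\geqslant0\mid \dim J/\rad^nJ=O(n^s)\}.
\]
By the splitting lemma~\cite{BW1}, every potential is equivalent to the sum of the
squares of some of the variables and a potential of order at least $3$ in the other
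variables. The latter potential has the same Jacobi algebra.

\subsection{Deformation algebras}\label{Sub:def}
Let $\fX$ be a noetherian formal $k$-scheme whose reduced subscheme $C$ is a
connected projective curve with irreducible components $C_i\cong\PP$. Let $I$ and
$I_i$ be the ideals of $C$ and $C_i$. By a \emph{subscheme} of $\fX$, we mean a
closed subscheme of some $X_n=V(I^n)$. It is projective of dimension at most $1$.

A coherent sheaf is \emph{acyclic} if all its cohomology groups vanish. On a
projective scheme of dimension at most $1$, the image of a morphism between acyclic
sheaves is acyclic, and an acyclic sheaf has no nonzero subsheaf with finite
support. So the acyclic sheaves form an abelian category in which every object has
finite length.

Put $S_i=\co_{C_i}(-1)$ and let $\cs$ be the category of $\co_\fX$-modules having a
finite filtration with factors among the $S_i$. It is abelian, with simple objects
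$S_i$ and finite-dimensional spaces $\Hom$ and $\Ext^1$. Thus it is the category of
finite-dimensional modules over a unique complete basic algebra $\Adef$. This is
the algebra which pro-represents the noncommutative deformations of the collection
$(S_i)$, see~\cite{Ka,DW2,BB}. It is finite-dimensional if and only if the Loewy
lengths in $\cs$ are bounded. An object of Loewy length $c$ is annihilated by $I^c$.

\subsection{Contraction algebras}\label{Sub:con}
\begin{Def}
A \emph{contraction} of $\fX$ is a projective morphism $f\colon Y\to\Spec R$, where
$R$ is a complete noetherian local $k$-algebra with residue field $k$, such that
$\mathbf{R}f_*\co_Y=\co$ and $\fX$ is the completion of $Y$ along the closed fibre.
It is \emph{isolated} if it is an isomorphism over the complement of the closed
point.
\end{Def}
The fibres of a contraction have dimension at most $1$. So $H^2$ vanishes on
coherent sheaves on $Y$, and $H^1$ vanishes on globally generated ones.

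Suppose that $f$ is birational and $C$ is irreducible. Van den Bergh~\cite{VdB}
constructed a basic tilting bundle $\co_Y\oplus\mathcal{N}$. Let $A$ be its
endomorphism algebra and $e$ the idempotent of $\co_Y$, so that $eAe=R$. The
\emph{contraction algebra} is $\Acon=A/AeA$. The tilting equivalence identifies
$\cs$ with the category of $A$-modules of finite length annihilated by $e$. Hence
$\Acon\cong\Adef$, see~\cite{DW2,BB}.

\section{Acyclic sheaves and contractibility}\label{Sec:contract}

We keep the notation of Section~\ref{Sub:def}. A pure sheaf $F$ of dimension one with
$\chi(F)=0$ is \emph{stable} if $\chi(F')<0$ for all subsheaves $0\neq F'\neq F$.

\subsection{Curves of arithmetic genus zero}
For fibres of contractions, the following lemma is well known~\cite{VdB,BB}. We need
it before a contraction is available.

\begin{Lem}\label{Lem:acyclic}
Let $Z$ be a projective scheme of dimension at most $1$ with $H^1(\co_Z)=0$.
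\begin{itemize}
\item[a)] Every simple acyclic sheaf on $Z$ is of the form $\co_D(-1)$, where
$D\cong\PP$ is a reduced irreducible component of $Z$.
\item[b)] The same holds for every stable sheaf $F$ on $Z$ with $\chi(F)=0$.
\end{itemize}
\end{Lem}
\begin{proof}
Every closed subscheme $Z'$ of $Z$ has $H^1(\co_{Z'})=0$. In particular, the reduced
components of dimension one are isomorphic to $\PP$.

a) We use induction on the sum $\mu(Z)$ of the lengths of $\co_Z$ at the generic
points of these components. Let $E$ be a simple acyclic sheaf. Replacing $Z$ by a
closed subscheme, we may assume that $E$ is faithful. Then
$H^0(\co_Z)\subseteq\End(E)=k$. So the ideal $N$ of a reduced component $D$ is
acyclic. If $N=0$, the claim is clear.

Suppose that $N\neq0$. Its annihilator is nonzero at the generic point of $D$, so $N$
lives on a closed subscheme with smaller $\mu$. By induction, $N$ contains an ideal
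$S\cong\co_{D'}(-1)$. If $\Hom(E,S)\neq0$, then $E\cong S$. Otherwise, all line
bundle summands of $E|_{D'}$ have nonnegative degree, so $H^1(S\otimes E)=0$. Then
the subsheaf $SE$ of $E$ is acyclic. It is nonzero because $E$ is faithful. Thus
$E=SE$ is a sheaf on $D'$, and again the claim is clear.

b) A nonzero section of $F$ would generate a subsheaf $\co_{Z'}$ with
$\chi(\co_{Z'})>0$. So $F$ is acyclic, and it is simple by stability.
\end{proof}

\subsection{Curves of positive arithmetic genus}
The choice of $Z$ in the next proof imitates Laufer's minimally elliptic
cycle~\cite{La}.

\begin{Prop}\label{Prop:family}
Suppose that $H^1(\co_{X_n})\neq0$ for some $n$. Then there are a subscheme $Z$ of
$\fX$, a discrete valuation ring $O\supset k$ with residue field $k$ and fraction
field $K$, and a nonzero $O$-flat coherent sheaf $\cf$ on $Z_O$ such that
\begin{itemize}
\item[1)] the special fibre of $\cf$ lies in $\cs$,
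\item[2)] $\Hom(S_i\otimes K,\cf_K)=0$ for all $i$.
\end{itemize}
\end{Prop}
\begin{proof}
Let $Z$ be minimal among the subschemes with $H^1(\co_Z)\neq0$. It is connected, and
$\co_Z$ has no subsheaf with finite support. So $Z$ is a Cohen--Macaulay curve. Let
$\omega_Z$ be its dualizing sheaf.

\emph{Step 1: There is a stable sheaf $F$ with $\chi(F)=0$ which is generically
isomorphic to $\co_Z$.}

By duality, there is a nonzero morphism $\co_Z\to\omega_Z$. Its image $\co_{Z'}$ has
$H^1(\co_{Z'})\neq0$, again by duality. Hence $Z'=Z$ and the morphism is injective.
The two sheaves have the same lengths at the generic points, so the cokernel has
finite length. In particular, the local rings at the generic points are
self-injective. Since $\chi(\omega_Z)=-\chi(\co_Z)$, we can choose
$\co_Z\subseteq F\subseteq\omega_Z$ with $\chi(F)=0$.

Let $F''$ be a quotient of $F$ other than $0$ and $F$. The image of $\co_Z$ in $F''$
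has finite colength, and it is the structure sheaf of a proper closed subscheme of
$Z$. So $H^1(F'')=0$ and $H^0(F'')\neq0$. Thus $\chi(F'')>0$, and $F$ is stable.

\emph{Step 2: A fixed point.}

Let $M$ be the projective moduli scheme of semistable sheaves on $Z$ with the Hilbert
polynomial of $F$. Its closed points correspond to direct sums of stable sheaves
\cite[Theorems 4.3.3 and 4.3.4]{HL}. We have $H^0(\co_Z)\subseteq\End(F)=k$, so there
is a Poincar\'e bundle and $\Pic^0(Z)$ acts on $M$ by tensor product. This group is
connected and commutative. It is linear because the components of $Z$ are rational
\cite[Section 9.2]{BLR}. By Borel's fixed point theorem, the closure of the orbit of
$[F]$ contains a fixed point $[F']$, where $F'$ is a direct sum of stable sheaves with
$\chi=0$.

\emph{Step 3: The sheaf $F'$ is a direct sum of copies of the $S_i$.}

By Lemma~\ref{Lem:acyclic} and the minimality of $Z$, it suffices to show that no
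stable summand of $F'$ is faithful. Suppose that one is. A faithful module over a
self-injective local artinian ring has a nonzero free summand. Comparing Hilbert
polynomials, we see that $F'$ is stable and generically isomorphic to $\co_Z$. So
$\mathcal{A}=\mathcal{E}nd(F')$ is commutative and $\mathcal{A}/\co_Z$ has finite
length. Put $\widetilde Z=\Spec\mathcal{A}$.

For $L\in\Pic^0(Z)$, we have $F'\otimes L\cong F'$, and therefore
\[
\mathcal{A}\otimes L=\mathcal{H}om(F',F'\otimes L)\cong\mathcal{A}
\]
as $\mathcal{A}$-modules. Thus $\Pic^0(Z)\to\Pic^0(\widetilde Z)$ is trivial. Its
tangent map $H^1(\co_Z)\to H^1(\mathcal{A})$ is surjective, so $H^1(\mathcal{A})=0$.
We apply Lemma~\ref{Lem:acyclic} to the faithful stable sheaf $F'$ on $\widetilde Z$
and obtain $\widetilde Z\cong\PP$. Then $Z$ is integral, so it is one of the $C_i$.
This contradicts $H^1(\co_Z)\neq0$.

\emph{Step 4: The family.}

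The scheme $M$ is a good quotient of an open subscheme $U$ of a Quot scheme. Let
$U'\subseteq U$ be the preimage of the orbit of $[F]$. The closure of $U'$ is
invariant, so its image in $M$ is closed and contains $[F']$. Choose a smooth
connected curve mapping to this closure, with one point over $[F']$ and all other
points in $U'$. It carries a flat family of sheaves. The special member is semistable
with stable factors among the $S_i$, so it lies in $\cs$. The other members have the
form $F\otimes L$. They are stable and different from the $S_i$, so they receive no
nonzero morphism from any $S_i$. We take for $O$ the local ring at the special point.
\end{proof}

\subsection{The contractibility criteria}

\begin{Thm}\label{Thm:criterion}
The formal scheme $\fX$ admits a contraction if and only if there is an integer $c$
with the following property.
\begin{itemize}
\item[$(*)$] For each $i$ and each $E\in\cs$, every morphism $I_i\to E$ factors
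through a subobject of $E$ in $\cs$ of Loewy length at most $c$.
\end{itemize}
\end{Thm}
\begin{proof}
Suppose that a contraction exists, and let $\fm$ be the maximal ideal of $R$. The sheaf
$\fm\co_Y$ is globally generated. So every morphism $I_i\to E$ factors through
$I_i/\fm\co_\fX$. Moreover $H^1(\fm\co_Y)=0$, which gives $H^0(\co_Y/\fm\co_Y)=k$. Thus
$I_i/\fm\co_\fX$ is acyclic. It lies in $\cs$ by Lemma~\ref{Lem:acyclic}, and $(*)$
follows. Conversely, assume $(*)$.

\emph{Step 1: We have $H^1(\co_{X_n})=0$ for all $n$.}

Otherwise, take $Z$, $O$ and $\cf$ as in Proposition~\ref{Prop:family}, and let $t$ be
a uniformizer. By semicontinuity, $\cf_K$ is acyclic. Choose $C_i$ in its support and
let $\fp\subseteq\co_Z$ be the ideal of $C_i$. The sheaf
$\mathcal{H}=\mathcal{H}om(\co_{C_i}\otimes K,\cf_K)$ is a nonzero vector bundle on
$\PP_K$ which receives no nonzero morphism from $\co(-1)$. Hence
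\[
0\neq H^1(\mathcal{H})\subseteq\Ext^1_{Z_K}(\co_{C_i}\otimes K,\cf_K)
\cong\Hom(\fp\otimes K,\cf_K).
\]
Clearing denominators, we get a nonzero morphism $\psi\colon\fp\otimes O\to\cf$.

The sheaves $\cf_n=\cf/t^n\cf$, viewed on $Z$, lie in $\cs$. By 2) and flatness,
$\Hom(S_j,\cf_n)$ is the $t^n$-torsion of the finitely generated $O$-module
$\Ext^1_{Z_O}(S_j\otimes O,\cf)$. So there is an integer $a$ such that $t^a$
annihilates the socle of $\cf_n$ in $\cs$ for every $n$. By flatness, this socle maps
to zero in $\cf_{n-a}$. By induction, every subobject of $\cf_n$ of Loewy length at most
$c$ maps to zero in $\cf_{n-ca}$. We apply $(*)$ to the composition
$I_i\to\fp\to\cf_n$ and find that $\psi$ is divisible by $t^{n-ca}$ for all $n>ca$.
Thus $\psi=0$, a contradiction.

\emph{Step 2: Finitely many global functions generate an ideal of definition.}

The ring $R_n=H^0(\co_{X_n})$ is local artinian. Let $\fm_n$ be its maximal ideal and
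$Z_n\subseteq X_n$ the subscheme defined by $\fm_n\co_{X_n}$. By Step 1, this ideal has
$H^1=0$. So $H^0(\co_{Z_n})=k$, and the ideal $N$ of $C_1$ in $Z_n$ is acyclic. By
Lemma~\ref{Lem:acyclic}, it lies in $\cs$. It is a quotient of $I_1$, so $(*)$ gives
$I^cN=0$. Therefore
\[
I^{c+1}\co_{X_n}\subseteq\fm_n\co_{X_n}\quad\text{for all }n.
\]
Put $R=\varprojlim R_n$. Since the $R_n$ are finite-dimensional, $R$ and $R_n$ have the
same image in $R_{c+2}$ for large $n$. So there are $g_1,\dots,g_s\in H^0(\fX,I)$ with
$I^{c+1}\subseteq(g_1,\dots,g_s)+I^{c+2}$. By Nakayama's lemma, we have
$I^{c+1}\subseteq(g_1,\dots,g_s)\subseteq I$.

\emph{Step 3: Algebraization.}

By Step 2, the $g_j$ define a proper adic morphism $\fX\to\Spf k[[T_1,\dots,T_s]]$. An
ample line bundle on $C$ lifts to $\fX$, since $H^2$ vanishes on a curve. By
\cite[5.4.5]{EGA}, $\fX$ is the completion of a projective
$k[[T_1,\dots,T_s]]$-scheme $Y$. By the theorem on formal functions and Step 1, we have
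$\mathbf{R}\Gamma(Y,\co_Y)=R$. In particular, the local ring $R$ is finite over
$k[[T_1,\dots,T_s]]$. Thus $Y\to\Spec R$ is a contraction.
\end{proof}

\begin{Thm}\label{Thm:isolated}
The algebra $\Adef$ is finite-dimensional if and only if $\fX$ admits an isolated
contraction. In this case, every contraction of $\fX$ is isolated.
\end{Thm}
\begin{proof}
Suppose that the Loewy lengths in $\cs$ are bounded by $c$. Then $(*)$ holds, so a
contraction exists. Let $f\colon Y\to\Spec R$ be any contraction. Since $f_*\co=\co$, it
suffices to show that the fibres over the non-closed points are finite.

If not, there is a prime $\mathfrak{q}$ with $\dim R/\mathfrak{q}=1$ whose fibre has
dimension $1$. Choose a finite extension $K$ of the residue field at $\mathfrak{q}$ and
an integral curve in $Y_K$ with a $K$-point. The integral closure $O$ of
$R/\mathfrak{q}$ in $K$ is a discrete valuation ring which is finite over $R$. Let $t$ be
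a uniformizer and $\Sigma\subseteq Y_O$ the closure of the curve. The $K$-point extends
to a section of $\Sigma\to\Spec O$. Let $\mathcal{G}\neq0$ be its ideal. We have
$H^1(\co_\Sigma)=0$. Moreover, $H^0(\co_\Sigma)$ is a domain which is finite over $O$ and
retracts onto $O$, so it equals $O$. Thus $\mathcal{G}$ is acyclic and $O$-flat. By
Lemma~\ref{Lem:acyclic}, the direct images of the sheaves $\mathcal{G}/t^n\mathcal{G}$ on
$Y$ lie in $\cs$. So all of them are annihilated by $\fm^c$. This is impossible, because
$\fm^cO\neq0$.

Conversely, let $f$ be an isolated contraction and $L$ an ample line bundle on $Y$.
Generators of the $R$-module $H^1(L^{-1})$ give an extension
\[
0\to L^{-1}\to N\to\co_Y^{\,b}\to0
\]
with $H^1(N)=0$. Let $P$ be the quotient of $N$ by the subsheaf generated by its global
sections. It is acyclic and supported on $C$, so it lies in $\cs$. For $E\in\cs$, we have
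\[
\Hom(P,E)=\Hom(N,E)=H^0(E\otimes L).
\]
This functor is exact on $\cs$ and nonzero on each $S_i$. Thus $P$ is a projective
generator of $\cs$, and $\Adef$ is finite-dimensional.
\end{proof}

\begin{Cor}\label{Cor:Artin}
Suppose that $\fX$ is the completion of a variety $X$ along $C$. Then $\Adef$ is
finite-dimensional if and only if there is a proper morphism $g\colon X\to X'$ to an
algebraic space such that $g(C)$ is a point $p$, the map
$X\setminus C\to X'\setminus\{p\}$ is an isomorphism, and
$\mathbf{R}g_*\co_X=\co_{X'}$.
\end{Cor}
\begin{proof}
The completion of an isolated contraction is a formal modification $\fX\to\Spf R$. By
Artin's theorem \cite[Theorem 3.1]{Ar}, every formal modification with source $\fX$ is
the completion of a modification $g\colon X\to X'$ of algebraic spaces. The theorem on
formal functions gives $\mathbf{R}g_*\co_X=\co_{X'}$. Conversely, the base change of $g$
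to the completed local ring at $p$ is projective, because its closed fibre is a curve. So
it is an isolated contraction.
\end{proof}

If $X$ is a smooth threefold and $K_X\cdot C_i=0$ for all $i$, the last condition holds
for any such $g$ with normal target, by Kawamata--Viehweg vanishing. So in this case, $C$
is contractible if and only if it is nc rigid.

\section{Potentials of at least cubic growth}\label{Sec:growth}

\subsection{Semicontinuity}
Suppose that the arrows of a quiver carry positive integer weights. The \emph{order} of a
potential is the least weight of its terms. Lower bounds of the following kind go back to
Iyudu--Smoktunowicz and Iyudu--Shkarin~\cite{ISm,ISh}. See~\cite{CT} for related results
on quivers.

\begin{Lem}\label{Lem:GS}
Let $W_0$ be a homogeneous potential of weight $d$ on a finite quiver $Q$ whose arrows have
weights less than $d$. Suppose that the Ginzburg dg algebra $\Gamma(Q,W_0)$ has its
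cohomology concentrated in degree $0$. Then for every potential $W$ of order at least $d$
and every $n$, we have
\[
\dim\Jac(Q,W)/\rad^n\geqslant\dim\Jac(Q,W_0)_{<n},
\]
where the subscript denotes the part of weight less than $n$.
\end{Lem}
\begin{proof}
Give the generator $a^*$ of the Ginzburg algebra the weight $d-\mathrm{wt}(a)$, and the
loops of degree $-2$ the weight $d$. Let $\Gamma_s$ be the quotient of
$\Gamma(Q,W_0+s(W-W_0))$ by the paths of weight at least $n$. It is a finite-dimensional
complex whose differential depends polynomially on $s$. Its cohomology is concentrated in
degree $0$ for $s=0$, hence for general $s$. The Euler characteristic is constant, so
$\dim H^0(\Gamma_s)=\dim H^0(\Gamma_0)$ for general $s$. By semicontinuity, we get
$\dim H^0(\Gamma_1)\geqslant\dim H^0(\Gamma_0)$. Finally, $H^0(\Gamma_1)$ is a quotient of
$\Jac(Q,W)/\rad^n$.
\end{proof}

The potentials $[p,q]r$ and $[p,q]^2$ define the polynomial ring in three variables and the
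enveloping algebra of the Heisenberg Lie algebra. Both are graded $3$-Calabi--Yau algebras
of cubic growth, so they are resolved by their Ginzburg algebras~\cite[Section 5.3]{Gi}.
This property and the cubic growth survive two operations.

First, we may add a variable $u$ and the term $u^2$. Since $d(u^*u^*)=2[u,u^*]$, this takes
the free product with the tensor algebra of an acyclic complex. Second, we may pass to the
covering quiver of a $\mathbb{Z}/m$-grading for which the potential has degree $0$. This
takes a smash product.

Let $Q(m)$ be the quiver with $m$ vertices, a loop $u_i$ at each vertex, and a further
arrow $a_{ij}$ for each ordered pair $(i,j)$, including $i=j$. We apply the two operations
to $[p,q]^2$ with degrees $0,1$ in $\mathbb{Z}/2$, and to $[p,q]r$ with degrees $0,1,2$ in
$\mathbb{Z}/3$. Lemma~\ref{Lem:GS} then gives a constant $\gamma>0$ such that
\begin{equation}\label{eq:cubic}
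\dim\Jac(Q(m),W')/\rad^n\geqslant\gamma n^3
\end{equation}
for all $n$ and all $W'$ of order at least $d$, in each of the following cases.
\[
\begin{array}{c|ccccc}
&m&\mathrm{wt}(u_i)&\mathrm{wt}(a_{ii})&\mathrm{wt}(a_{ij}),\ i\neq j&d\\\hline
\mathrm{(i)}&2&2&1&1&4\\
\mathrm{(ii)}&3&3&2&2&6\\
\mathrm{(iii)}&2&3&2&1&6
\end{array}
\]

\subsection{The excluded potentials}
\begin{Prop}\label{Prop:bad}
We have $\Jdim\Jac(W)\geqslant3$ in each of the following cases.
\begin{itemize}
\item[a)] There are at least three variables, and all terms of $W$ have length at least $3$.
\item[b)] There are two variables $x,y$, and $W$ has order at least $2\alpha+2\beta$ for some
weights $\alpha,\beta$ of $x,y$.
\item[c)] $W=x^3/3+V(x,y)$, and each term of $V$ has $y$-degree at least $4$.
\item[d)] $W=y^4/4+V(x,y)$, and each term of $V$ has $x$-degree at least $3$.
\item[e)] $W=x^3/3+V(x,y)$, and each term of $V$ has $y$-degree at least $3$ and length at
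least $5$.
\end{itemize}
\end{Prop}
\begin{proof}
Part b), and part a) for three variables, follow from Lemma~\ref{Lem:GS}. For $r\geqslant4$
variables, let $h(t)$ be the Hilbert series of the radical filtration. The
Golod--Shafarevich--Vinberg inequality~\cite{Vi} says that $h(t)(1-rt+rt^2)\geqslant1$ for
all $0<t<1$ at which $h$ converges. So $h$ diverges at $1/2$, and $\Jdim=\infty$.

For the other cases, we split the vertex by a deformation. In d), we exchange the names of
$x$ and $y$. Then $W=x^{m+1}/(m+1)+V$, with $m=2$ in c) and e) and $m=3$ in d). We show that
$\dim\Jac(W)/\rad^{3n}\geqslant\gamma n^3$. For a fixed $n$, we may drop the terms of length
greater than $3n+4$ and so assume that $W$ is a polynomial.

\emph{Step 1: Reduction to $Q(m)$.}

Let $W_\eps$ be a polynomial potential over $k[\eps]$, possibly with linear terms, which
specializes to $W$ at $\eps=0$. Put $\pi=x^m-\eps$ and
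$\mathfrak{k}=(\pi,y)\subseteq k[\eps]\langle x,y\rangle$. The products
\[
x^{i_0}\pi^{j_0}\,y\,x^{i_1}\pi^{j_1}\,y\cdots y\,x^{i_l}\pi^{j_l}\qquad(0\leqslant i_\nu<m)
\]
form a basis over $k[\eps]$, and $\mathfrak{k}^n$ is spanned by those with
$l+\sum j_\nu\geqslant n$. So
\[
B=k[\eps]\langle x,y\rangle/(\mathfrak{k}^n,\partial_xW_\eps,\partial_yW_\eps)
\]
is a finite $k[\eps]$-module. Its fibre at $0$ is a quotient of $\Jac(W)/\rad^{3n}$. By
semicontinuity, it suffices to bound the fibres at $\eps\neq0$ from below.

Let $\zeta_i$ be the $m$ roots of $\pi$. The substitution
\[
x\mapsto\sum_i(\zeta_ie_i+u_i),\qquad y\mapsto\sum_{i,j}a_{ij}
\]
turns $W_\eps$ into a potential $W'$ on $Q(m)$, once the trivial paths are omitted. In our
cases $W'$ will have no linear terms. By the chain rule, all components of
$\partial_yW_\eps$ and the diagonal components of $\partial_xW_\eps$ vanish in
$J'=\Jac(Q(m),W')/\rad^n$. The idempotents $e_i$ are polynomials in $x$ in $J'$. Since
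$[x,\partial_xW_\eps]=-[y,\partial_yW_\eps]=0$ in $J'$, the other components of
$\partial_xW_\eps$ vanish as well. Thus $J'$ is a quotient of the fibre of $B$. It remains to
choose $W_\eps$ so that \eqref{eq:cubic} applies.

\emph{Step 2: The choice of $W_\eps$.}

The potential $x^{m+1}/(m+1)-\eps x$ contributes only powers $u_i^j$ with $j\geqslant2$. So
in c) and d), we take $W_\eps=W-\eps x$ and use (i) and (ii) respectively.

In e), we use (iii). Write $\eps=s^2$ and label the vertices by the signs of the roots
$\pm s$. The only cycles of weight less than $6$ with at least three arrows $a_{ij}$ are
\[
\tau_+=a_{++}a_{+-}a_{-+},\qquad\tau_-=a_{--}a_{-+}a_{+-},\qquad\tau=(a_{+-}a_{-+})^2.
\]
Their coefficients in $V$ have the form $f(s)$, $f(-s)$ and $g(s)$, where $g$ is even. Since
the terms of $V$ have length at least $5$, the polynomial $f$ is divisible by $s^2$ and
$g(0)=0$. Their coefficients in $c_0y^3+c_1xy^3+c_2y^4$ are $3c_0+sc_1$, $3c_0-sc_1$ and
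$2c_2$. So there are $c_0,c_1,c_2\in\eps k[\eps]$ such that the three cycles do not occur in
\[
W_\eps=W-\eps x-c_0y^3-c_1xy^3-c_2y^4.
\]
Then $W'$ has order at least $6$.
\end{proof}

\section{Necklace normal forms}\label{Sec:normal}

\subsection{The seven types}
Let $N_{p,q}$ be the sum of all words with $p$ letters $x$ and $q$ letters $y$. It is zero if
$p<0$ or $q<0$. For a central variable $z$, we have $(x+zy)^n=\sum_qN_{n-q,q}z^q$. Let
$\sigma_{p,q}$ be the potential $N_{p,q}/(p+q)$. It contains each cyclic word of bidegree
$(p,q)$ with a positive coefficient, and
\[
\partial_x\sigma_{p,q}=N_{p-1,q},\qquad\partial_y\sigma_{p,q}=N_{p,q-1}.
\]
A \emph{necklace potential} is a series $\sum c_{pq}\sigma_{p,q}$, cf.~\cite{BW2}.

\begin{Thm}\label{Thm:normal}
Let $W$ be a potential in $x,y$ whose terms have length at least $3$. Suppose that
$\Jdim\Jac(W)<3$. Then $W$ is equivalent to a necklace potential of the form
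\[
\Wini+(\text{terms of weight at least }N_0),
\]
where $\Wini$, $N_0$ and the weights $\alpha,\beta$ of $x,y$ are given by a row of the
following table, with $\lambda,\mu\neq0$. The number $d$ is the order of $\Wini$.
\[
\begin{array}{c|l|c|c|c}
\text{type}&\Wini&(\alpha,\beta)&d&N_0\\\hline
1&x^3/3+y^3/3&(1,1)&3&4\\
2&xy^2&(1,1)&3&4\\
3&x^3/3+xy^3&(3,2)&9&10\\
4&x^3/3+y^4/4+\lambda\sigma_{2,2}&(4,3)&12&15\\
5&x^3/3+y^4/4+\lambda\sigma_{2,3}&(4,3)&12&18\\
6&x^3/3+y^5/5+\lambda\sigma_{2,2}&(5,3)&15&19\\
7&x^3/3+y^4/4+\lambda\sigma_{2,4}+\mu\sigma_{3,3}&(4,3)&12&22
\end{array}
\]
\end{Thm}

The proof occupies this section.

\subsection{Changes of coordinates}
Fix weights $\alpha,\beta$. Let $\Lambda=k\langle\!\langle x,y\rangle\!\rangle$ and let $P$ be
the space of series of cyclic words. Subscripts such as ${\geqslant}n$ refer to weights. We call
an automorphism of $\Lambda$ \emph{unipotent} if it induces the identity on the graded algebra
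associated with the weight filtration.

Let $W\in P_{\geqslant d}$. Let $\fJ_n\subseteq\Lambda_{\geqslant n}$ be the closed span of the
elements $u(\partial_aW)u'$, where $a\in\{x,y\}$ and $u,u'$ are words with
$\mathrm{wt}(uu')+d-\mathrm{wt}(a)\geqslant n$. For $\delta\geqslant0$, let $G_\delta$ be the span
of the homogeneous elements $r$ such that
\[
r\in\fJ_{\mathrm{wt}(r)-\delta}+\Lambda_{>\mathrm{wt}(r)}.
\]
These are graded two-sided ideals of $k\langle x,y\rangle$, increasing with $\delta$. We use the
same symbols for the images of $\fJ_n$ and $G_\delta$ in $P$. By the chain rule, a unipotent
automorphism $\theta$ takes $\fJ_n(W)$ to $\fJ_n(\theta W)$. So $G_\delta$ is the same for $W$ and
$\theta W$.

\begin{Lem}\label{Lem:Newton}
Let $N>d+2\delta$ and $c\in\fJ_{N-\delta}+P_{>N}$. There is a unipotent automorphism $\theta$ such
that $\theta W\equiv W-c$ modulo $P_{>N}$, and $\theta-\mathrm{id}$ raises weights by at least
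$N-\delta-d$.
\end{Lem}
\begin{proof}
Put $j=N-\delta-d>0$. Modulo $P_{>N}$, we can write $c\equiv u\,\partial_xW+v\,\partial_yW$ with
$u\in\Lambda_{\geqslant\alpha+j}$ and $v\in\Lambda_{\geqslant\beta+j}$. Let $\theta(x)=x-u$ and
$\theta(y)=y-v$. The terms of $\theta W$ which are at least quadratic in $u,v$ have weight at least
$d+2j>N$.
\end{proof}

Suppose that the leading part of $W$ is $x^3/3+y^m/m$, where $m\in\{4,5\}$. Then $x^2$ and $y^{m-1}$
lie in $G_0$. A cyclic word is \emph{reduced} if it contains neither of them. Applying
Lemma~\ref{Lem:Newton} with $\delta=0$ to one weight after another, we transform $W$ by a unipotent
automorphism into a \emph{reduced form}
\[
x^3/3+y^m/m+h,
\]
where $h\in P_{>d}$ involves only reduced words.

\begin{Lem}\label{Lem:initial}
A potential as in Theorem~\ref{Thm:normal} is equivalent to an element of
$\Wini+P_{\geqslant N_0}$ for one of the seven types.
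\end{Lem}
\begin{proof}
A cyclic word of length $3$ in $x,y$ is determined by its bidegree. So the cubic part of $W$ is a
binary cubic form. It is nonzero by Proposition~\ref{Prop:bad}~b). After a linear change, we are in
type 1 or 2, or the cubic part is $x^3/3$. In the latter case, at least one of $y^4$, $xy^3$, $y^5$
occurs in $W$, by Proposition~\ref{Prop:bad}~b) with weights $(2,1)$. We rescale $y$ when needed.

Suppose that $y^4$ occurs. For the weights $(4,3)$, the leading part is $x^3/3+y^4/4$. In a reduced
form, $h$ is a series of cyclic words of length at least $2$ in the letters $a=xy$ and $b=xy^2$. The
words of weight less than $24$ are $a^2$, $ab$, $b^2$ and $a^3$, of weights $14$, $17$, $20$ and $21$.
If $a^2$ occurs, we assign type 4. If $a^2$ does not occur but $ab$ does, we assign type 5. If neither
occurs, then $a^3$ occurs by Proposition~\ref{Prop:bad}~c) and $b^2$ occurs by
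Proposition~\ref{Prop:bad}~d). We then assign type 7.

If $xy^3$ occurs and $y^4$ does not, we are in type 3.

In the remaining case, the leading part for the weights $(5,3)$ is $x^3/3+y^5/5$. By
Proposition~\ref{Prop:bad}~e), the word $(xy)^2$ occurs in a reduced form. It is the only reduced word
of weight $16$, $17$ or $18$. We assign type 6.

In types 4 to 7, we also put $\Wini$ into reduced form. The coefficients of the distinguished reduced
words are then fixed positive multiples of $\lambda$ and $\mu$. For type 7, notice that the substitution
made in weight $20$ creates new terms only in weights at least $28$. So for suitable $\lambda,\mu\neq0$,
the reduced forms of $W$ and $\Wini$ agree modulo $P_{\geqslant N_0}$. The claim follows.
\end{proof}

\subsection{Removing the other words}
\begin{Prop}\label{Prop:span}
Let $W\in\Wini+P_{\geqslant N_0}$, and let $c$ be a cyclic word of weight $N\geqslant N_0$. There are an
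integer $\delta\leqslant9$ with $N>d+2\delta$ and a necklace potential $\nu$ of order at least
$\max(N_0,N-1)$ such that
\[
c-\nu\in\fJ_{N-\delta}+P_{>N}.
\]
\end{Prop}
\begin{proof}
Let $(p,q)$ be the bidegree of $c$. We mostly use the following observation. If all cyclic words of
bidegree $(p,q)$ which are nonzero modulo $G_\delta$ are congruent to each other, then $c$ is congruent to
a multiple of $\sigma_{p,q}$ modulo $G_\delta$. In particular, we may assume that $p\geqslant2$. We write
$(e_1,\dots,e_p)$ for the cyclic word $xy^{e_1}\cdots xy^{e_p}$.

\emph{Types 1 and 2.} In type 1, we have $x^2,y^2\in G_0$, and only the words $(xy)^p$ survive. In type 2,
we have $y^2,xy+yx\in G_0$, and only $x^p$ and $x^py$ can survive.

\emph{Type 3.} The ideal $G_0$ contains $x^2+y^3$ and $N_{1,2}=xy^2+yxy+y^2x$. Hence it contains
$[y,N_{1,2}]=[y^3,x]$. By induction on $p$, we may work modulo $G_0$ and the words of weight $N$ with
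smaller $x$-degree. Then $y^3$ is central, and words containing $x^2$ vanish. So a nonzero word is a power
of $y^3$ times a word with all $e_i\in\{1,2\}$. On adjacent entries, the relation $N_{1,2}$ gives
$(2,1)\equiv-(1,2)$ and $(2,2)\equiv0$. So a word with two entries $2$ vanishes. A word with exactly one
entry $2$ is congruent to its negative, by rotation, and vanishes too. The remaining words are all
congruent to $y^{q-p}(xy)^p$.

\emph{Types 4, 5 and 7.} Modulo $G_0$, only the cyclic words in $a=xy$ and $b=xy^2$ survive. The bidegree
determines the numbers $i$ and $j$ of letters $a$ and $b$. If $i\leqslant1$ or $j\leqslant1$, there is only
one such word and we take $\delta=0$. So let $i,j\geqslant2$. Then $N\geqslant34$, and we may take
$\delta=9$. We compute $G_9$ from a reduced form of $W$, using the element
\[
\rho=[x,\partial_xh]=[x,\partial_xW]\in\fJ_{12}.
\]

In type 4, the leading part of $\rho$ gives $[xyx,y]\in G_2$. Hence $xy^e\cdot xyx\in G_2$ for all $e$, and
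all words under consideration vanish.

In type 5, the leading part of $\rho x$ gives $(ab+ba)x\in G_5$. So $a$ and $b$ anticommute in our cyclic
words. If $i$ or $j$ is odd, a rotation shows that $a^ib^j\equiv-a^ib^j$, and all words vanish. Otherwise,
the sum of all linear words with $i$ letters $a$ and $j$ letters $b$ is congruent to
$\binom{(i+j)/2}{i/2}a^ib^j$, because $(a+b)^2\equiv a^2+b^2$. In $P$, this sum is a nonzero multiple of
$\sigma_{p,q}$. So $c$ is congruent to a multiple of $\sigma_{p,q}$.

In type 7, there are $\lambda',\mu'\neq0$ with
\[
\rho\equiv[x,\ \lambda'y^2xy^2+\mu'yxyxy]\mod\Lambda_{\geqslant22}.
\]
The leading part of $\rho x$ gives $b^2x\in G_8$. In $y\rho y\in\fJ_{18}$, the terms with coefficient
$\lambda'$ have weight $26$ and contain $y^3$. Since $y^3\in\fJ_9+\Lambda_{\geqslant17}$, they lie in
$\fJ_{26}+\Lambda_{\geqslant34}$. So the terms of weight $27$ give
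\[
yxyxyxy^2-y^2xyxyxy\in G_9.
\]
We multiply by $x$ on the left, and then by $y$ on the right. This gives $a^3b-ba^3\in G_9$ and
$ba^2b\in G_9$. Thus a cyclic word $ba^{g_1}\cdots ba^{g_j}$ vanishes unless all $g_l$ are congruent to $1$
modulo $3$. The words with this property are congruent to each other.

\emph{Type 6.} Only words with all $e_i\in\{1,2,3\}$ survive modulo $G_0$. For $p=2$, they are determined by
their bidegrees, except for $(1,3)$ and $(2,2)$, of weight $22$. In $P$, we have
\[
y^3\partial_yW\equiv y^7+\lambda(xyxy^3+2x^2y^4)\mod P_{>22}.
\]
So $(1,3)$ is a multiple of $\sigma_{0,7}$ modulo $\fJ_{21}+P_{>22}$. Then $(2,2)$ is a combination of
$\sigma_{0,7}$ and $\sigma_{2,4}$. This proves the claim for $p=2$, with $\delta\leqslant1$.

For $p\geqslant3$, the surviving words have $N\geqslant24$, and we may take $\delta=2$. We compute $G_2$ from
a reduced form. For some $\lambda'\neq0$, we have
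\[
x^2+\lambda'yxy\in\fJ_{10}+\Lambda_{\geqslant14},\qquad y^4+\lambda'xyx\in\fJ_{12}+\Lambda_{\geqslant16}.
\]
Consider the moves $x^2\leftrightarrow yxy$ and $y^4\leftrightarrow xyx$ on words. A move links two words of
weights $n$ and $n+1$, which are nonzero multiples of each other modulo $\fJ_n+\Lambda_{\geqslant n+4}$. So a
word of weight $n$ lies in $G_2$ if it is linked to a word of weight $n+1$ through words of weight at least
$n-2$. We use three chains of moves, and record the changes of weight. The first is
\begin{equation}\label{eq:move}
xy^e\cdot xyx\xrightarrow{-1}xy^{e+4}\xrightarrow{+1}x\cdot xyx\cdot y^e\xrightarrow{+1}yxy^2xy^e.
\end{equation}
We abbreviate it by $\Rightarrow$. The other two are
\begin{gather*}
xy^e\cdot xy^2xy^2x\xrightarrow{-1}xy^e\cdot xyx\cdot xyx\Rightarrow yxy^2\cdot xy^e\cdot xyx
\Rightarrow yxy^3xy^2xy^e,\\
y^3xy^3\cdot xy^2xy\xrightarrow{-1}y^3\cdot xy^3\cdot xyx\cdot x\Rightarrow y^4xy^2xy^3x
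\xrightarrow{+1}xyx\cdot xy^2xy^3x.
\end{gather*}
So the first words of all three chains lie in $G_2$. By \eqref{eq:move}, a cyclic word with $p\geqslant3$
vanishes if it has an entry $1$. For $p=3$, the remaining words are determined by their bidegrees. For
$p\geqslant4$, the other two chains exclude the consecutive entries $2,2$ and $3,3,2$. Only $(3,3,\dots,3)$ and
$(2,3,\dots,2,3)$ remain, and their bidegrees differ.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:normal}]
By Lemma~\ref{Lem:initial}, we may assume that $W\in\Wini+P_{\geqslant N_0}$. Suppose that $W$ is a necklace
potential modulo $P_{\geqslant N}$, where $N\geqslant N_0$. We apply Proposition~\ref{Prop:span} and
Lemma~\ref{Lem:Newton} to its part of weight $N$. The resulting potential lies in $\Wini+P_{\geqslant N_0}$ and
is a necklace potential modulo $P_{>N}$. Since $\delta$ is bounded, the compositions of the automorphisms used
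converge as $N\to\infty$.
\end{proof}

\section{The realisation of Jacobi algebras}\label{Sec:real}

\subsection{The threefold of a necklace potential}
Let $W=\sum c_{pq}\sigma_{p,q}$ be a necklace potential and $J=\Jac(W)$. Reversing words preserves $W$, so $J$ is
isomorphic to its opposite. Put
\[
B(z,w)=\sum c_{pq}\,z^{-q}w^{p+q-1}.
\]
Let $\fX_W$ be obtained by gluing $\Spf k[z][[w,v]]$ and $\Spf k[z'][[w',v']]$ along
\[
z'=z^{-1},\qquad w'=z^{-1}w,\qquad v'=z^3v+z^2B(z,w).
\]
It is a smooth formal threefold. Its reduced subscheme is $C\cong\PP$, with ideal $I=(w,v)$, and the normal bundle
of $C$ has degree $-2$. We also put
\[
H_0=\sum c_{pq}N_{p-2,q},\qquad H_1=\sum c_{pq}N_{p-1,q-1},\qquad H_2=\sum c_{pq}N_{p,q-2}.
\]
The construction of $\fX_W$ and part a) below are taken from~\cite{Fe,AK,BW2}. We include a proof of a) because
part b) uses it.

\begin{Prop}\label{Prop:threefold}
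\begin{itemize}
\item[a)] There is an equivalence $V\mapsto E_V$ from the category of finite-dimensional $J$-modules to $\cs$. So
$\Adef\cong J$.
\item[b)] Every morphism $I\to E_V$ factors through $E_{Jm}$ for some $m\in V$ with $H_0m=H_1m=H_2m=0$.
\end{itemize}
\end{Prop}
\begin{proof}
a) The coordinate $z$ defines a retraction $\fX_W\to\PP$. The direct image of an acyclic sheaf is
$V\otimes\co(-1)$ for a finite-dimensional space $V$. We identify its sections on the two charts with $V[z]$ and
$z^{-1}V[z^{-1}]$. Then $w,v$ act by elements of $\End(V)[z]$, and $w',v'$ by elements of $\End(V)[z^{-1}]$. The
equation $w'=z^{-1}w$ means that $w=x+zy$ with $x,y\in\End(V)$. The equation
\[
z^{-2}v'-zv=B(z,x+zy)
\]
has a solution $(v,v')$ if and only if the coefficients of $z^0$ and $z^{-1}$ on the right vanish, and the solution
is then unique. These coefficients are $\partial_xW$ and $\partial_yW$. The solution commutes with $w$. Indeed, we
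have $[w,zv]=[w,z^{-2}v']$, where one side involves only positive powers of $z$ and the other only negative ones.

So a finite-dimensional $J$-module $V$ determines a sheaf $E_V$. Here $w$ and $v$ act nilpotently because their
coefficients lie in the radical of $J$. This functor is exact and fully faithful, and it sends the simple module to
$\co_C(-1)$. By the description above, its essential image is closed under extensions. So the image is $\cs$.

b) Let $\psi\colon I\to E_V$ be a morphism. Since $\psi(w')=z^{-1}\psi(w)$, the element $m=\psi(w)$ lies in $V$. We
have
\[
z^{-2}\psi(v')-z\psi(v)=\sum c_{pq}\,z^{-q}(x+zy)^{p+q-2}m.
\]
The powers $z^0$, $z^{-1}$ and $z^{-2}$ do not occur on the left. Their coefficients on the right are $H_0m$, $H_1m$
and $H_2m$. The same equation shows that $\psi(v)$ and $\psi(v')$ have their coefficients in $Jm$.
\end{proof}

\begin{Lem}\label{Lem:bound}
Let $W$ be a necklace potential of one of the seven types of Theorem~\ref{Thm:normal}. Let $V=Jm$ be a
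finite-dimensional module with $H_0m=H_1m=H_2m=0$. Then $\dim V\leqslant5$.
\end{Lem}
\begin{proof}
Put $V_{\geqslant n}=\Lambda_{\geqslant n}m$. We call a word $u$ \emph{redundant} if $um\in V_{>\mathrm{wt}(u)}$. Left
multiples of redundant words are redundant. Since $V$ is nilpotent, it is spanned by the elements $um$ with $u$ not
redundant.

In types 1 and 2, both $x$ and $y$ are leading parts of some $H_j$, so $\dim V\leqslant1$. In the other types, $H_0$
has leading part $x$, so $x$ is redundant.

In types 3 and 4, the leading parts of $H_1$ and $H_2$ are nonzero multiples of $y^2$ and $xy+yx$, in some order. So
$y^2$ and $xy$ are redundant, and only $1,y$ remain.

In types 5, 6 and 7, the leading part of $\partial_xW$ is $x^2$, so every word containing $x^2$ is redundant. In type 5,
the leading parts of $H_2$ and $H_1$ are $y^2$ and $\lambda(xy^2+yxy+y^2x)$. So $y^2$ and $yxy$ are redundant, and only
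$1,y,xy$ remain.

In type 6, the leading part of $H_2$ is $y^3$, and
\begin{gather*}
H_0\in x+\lambda y^2+\Lambda_{\geqslant9},\qquad H_1\in\lambda(xy+yx)+\Lambda_{\geqslant11},\\
\partial_xW\in x^2+\lambda(xy^2+yxy+y^2x)+\Lambda_{\geqslant14}.
\end{gather*}
So $y^3$ and $xy$ are redundant. From $xH_1m=0$, we get $(x^2y+xyx)m\in V_{\geqslant16}$. We rewrite the first term
using $\partial_xW$ and the second using $H_0$. This gives
\[
(2xy^3+yxy^2+y^2xy)m\in V_{\geqslant16}.
\]
These three words have weight $14$, and the first and the last are redundant. So $yxy^2$ is redundant, and only
$1,y,y^2,xy^2$ remain.

In type 7, we have
\[
H_0\in x+\Lambda_{\geqslant12},\quad H_2\in y^2+\Lambda_{\geqslant14},\quad
\partial_xW\in x^2+\Lambda_{\geqslant16},\quad\partial_yW\in y^3+\Lambda_{\geqslant17}.
\]
So $um\in V_{\geqslant\mathrm{wt}(u)+8}$ if $u$ ends in $x$ or $y^2$, or contains $x^2$ or $y^3$. Since
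$H_1\in\lambda N_{1,3}+\mu N_{2,2}+\Lambda_{\geqslant15}$, we obtain
\[
(\lambda y^2xy+\mu xyxy)m\in V_{\geqslant15}.
\]
Thus $y^2xy$, of weight $13$, is redundant. Multiplying by $y$, we find that $yxyxy$, of weight $17$, is redundant. Only
$1,y,xy,yxy,xyxy$ remain.
\end{proof}

\subsection{The main theorem}
\begin{Thm}\label{Thm:main}
For a potential $W$ in finitely many variables, the following statements are equivalent.
\begin{itemize}
\item[a)] $\Jdim\Jac(W)\leqslant1$.
\item[b)] $\Jdim\Jac(W)<3$.
\item[c)] There are a complete local normal Gorenstein $k$-algebra $R$ of dimension $3$ and a projective crepant resolution
$f\colon Y\to\Spec R$ with reduced closed fibre $\PP$ such that $\Jac(W)\cong\Acon$.
\end{itemize}
In this case, $\Jac(W)$ is finite-dimensional if and only if $f$ is a flopping contraction, i.e.\ an isomorphism away from
the closed fibre.
\end{Thm}
\begin{proof}
Clearly a) implies b). Assume c). The algebra $\Acon$ is a finite $R$-module supported on the image of the exceptional
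locus~\cite{DW2}, which has dimension at most $1$. Since $\fm\Acon\subseteq\rad\Acon$, we get a). Now assume b).

\emph{Step 1: The contraction.}

By the splitting lemma and Proposition~\ref{Prop:bad}~a), we may assume that there are exactly two variables, and that
either $W=x^2/2+g(y)$ or all terms of $W$ have length at least $3$. In the first case, $W$ is a necklace potential with
$H_0=1$. In the second case, by Theorem~\ref{Thm:normal}, we may assume that $W$ is a necklace potential of one of the seven
types. In both cases, Proposition~\ref{Prop:threefold} and Lemma~\ref{Lem:bound} show that $\fX_W$ satisfies $(*)$ with
$c=5$. By Theorem~\ref{Thm:criterion}, there is a contraction $f\colon Y\to\Spec R$ of $\fX_W$.

\emph{Step 2: It is a crepant resolution.}

All closed points of $Y$ lie on $C$. So $Y$ is regular and connected of dimension $3$, and $R=H^0(\co_Y)$ is a normal domain.
Let $\omega_R^\bullet$ be a dualizing complex of $R$. Then $f^!\omega_R^\bullet$ is a shift of a line bundle $\omega_Y$. By
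adjunction, $\omega_Y$ has degree $0$ on $C$. Line bundles on $Y$ are determined by their degree on $C$
\cite[Lemma 3.4.3]{VdB}, so $\omega_Y\cong\co_Y$.

If the generic fibre of $f$ were a curve, it would have trivial dualizing sheaf and $H^1(\co)=0$, contrary to Serre duality.
So $f$ is generically finite. Since $f_*\co=\co$, it is birational. By Grothendieck duality and $\mathbf{R}f_*\co=\co$, the
complex $\omega_R^\bullet\cong\mathbf{R}f_*f^!\omega_R^\bullet$ is a shift of $R$. Thus $R$ is Gorenstein and $f$ is crepant.

Finally, we have $\Acon\cong\Adef\cong\Jac(W)$ by Section~\ref{Sub:con} and Proposition~\ref{Prop:threefold}. This proves c).
The last statement follows from Theorem~\ref{Thm:isolated}.
\end{proof}

The contraction algebra of a smooth irreducible flop is known to be a finite-dimensional Jacobi algebra, see~\cite{BW1,HK}.
So the theorem identifies the two classes of algebras. The rings $R$ in c) are compound Du Val singularities~\cite{Re}.

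\begin{Ex}
Consider $W=x^3/3+y^4/4+s\,(xy^2)^2+t\,(xy)^3$. If $st\neq0$, it is a reduced form of type 7. The proofs above then show that
$\Jac(W)$ is a contraction algebra, and that this remains true after adding any terms of weight at least $22$. If $st=0$,
then $\Jdim\Jac(W)\geqslant3$ by Proposition~\ref{Prop:bad}~c) and d).
\end{Ex}

\subsection{Relation with cluster categories}
We return to the picture of~\cite{Wu}. For a quiver with one vertex, the boundary algebra can always be chosen commutative.

\begin{Cor}
Let $W$ be a potential such that $\Jac(W)$ is finite-dimensional. Then $\Jac(W)$ is a symmetric algebra. The cluster
category $\mathcal{C}_W$ of the completed Ginzburg algebra of $W$ is triangle equivalent to the stable category
$\underline{\mathrm{CM}}\,R$ of an isolated compound Du Val singularity $R$.
\end{Cor}
\begin{proof}
Take $R$ as in Theorem~\ref{Thm:main}. The category $\underline{\mathrm{CM}}\,R$ is $2$-Calabi--Yau with
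$\Sigma^2\cong\mathrm{id}$, and it has a cluster-tilting object with endomorphism algebra $\Acon$, see~\cite{JKM}. Hence
$\Jac(W)\cong\Acon$ is symmetric.

The category $\mathcal{C}_W$ is Hom-finite, idempotent complete, algebraic and $2$-Calabi--Yau, and it has a cluster-tilting
object $T$ with endomorphism algebra $\Jac(W)$, see~\cite{Am,KY}. This algebra is self-injective, so $\Sigma^2T\cong T$ by
\cite[Proposition 3.6]{IO}. By \cite[Theorem A]{JM}, such a category is determined by the algebra $\End(T)$ together with an
invertible bimodule which is stably isomorphic to the fourth bimodule syzygy of this algebra. Over a connected algebra, an
invertible bimodule with this property is unique up to isomorphism. So the two categories are equivalent.
\end{proof}

\end{document}
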